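\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\num}{num}

\title{Pair Correlations in Measure via Additive Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Dilate a set of $N$ integers by a real number $\alpha$ and reduce it modulo~$1$. We
show that, as $N\to\infty$, the pair correlations of the resulting points converge in
measure to the Poisson law if and only if the additive energy of the set is $o(N^3)$.
Earlier criteria involving only the energy required a saving of a power of $\log N$.
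Our proof bounds the mean error by a fixed power of the normalized energy, uniformly
in the size and the diameter of the set. It also yields almost everywhere results,
without any estimate for GCD sums.
\end{abstract}

\section{Introduction}

Let $A$ be a set of $N\ge2$ integers, and write $\|x\|$ for the distance from a real
number $x$ to~$\Z$. For $s>0$ and real $\alpha$, the \emph{pair correlation function}
of $\alpha A$ modulo~$1$ is
\[
R_A(s,\alpha)=\frac1N\,\#\bigl\{(a,b)\in A^2: a\ne b,\ \|\alpha(a-b)\|\le s/N\bigr\}.
\]
For $N$ independent uniform points on the circle, the corresponding quantity tends
to~$2s$. Accordingly, a sequence of sets $A_j$ with $|A_j|\to\infty$ is called
\emph{Poissonian at $\alpha$} if $R_{A_j}(s,\alpha)\to2s$ for every $s>0$.

Let $r(h)$ be the number of pairs $(a,b)\in A^2$ with $a-b=h$. The \emph{additive
energy} $E(A)=\sum_h r(h)^2$ counts the solutions in $A$ of $a_1+a_2=a_3+a_4$. We
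will use the \emph{normalized energy}
\[
\eta(A)=\frac1{N^3}\sum_{h\ne0}r(h)^2=\frac{E(A)-N^2}{N^3},
\]
which lies between $1/(2N)$ and~$1$. The notation $X\ll Y$ means $X\le CY$; unless
we are discussing a fixed infinite sequence, $C$ is an absolute constant.

We will prove that $R_{A_j}(s,\cdot)\to2s$ in measure on $[0,1]$ for every $s>0$ if
and only if $\eta(A_j)\to0$. Nothing is assumed about the rate at which $\eta(A_j)$
tends to~$0$, or about the density of the sets.

Much of the metric theory of pair correlations has been guided by the idea that a
typical dilate of $A$ looks random unless $A$ has about as many additive relations as
an arithmetic progression. For almost everywhere convergence this idea is known to be
false. Our theorem says that for convergence in measure it is exactly right.

We state the theorem in Section~2, where we also compare it with earlier work and give
applications and an example. Three lemmas are collected in Section~3, and the theorem
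is proved in Section~4.

\section{Discussion of the Theorem}

Most earlier work concerns the sets $A_N$ formed by the first $N$ terms of an
increasing sequence of integers. The sequence is called \emph{metric Poissonian} if
these sets are Poissonian at almost every~$\alpha$. Rudnick and Sarnak~\cite{RS}
proved that the $k$th powers have this property for $k\ge2$, and Rudnick and
Zaharescu~\cite{RZ} proved it for lacunary sequences. Aistleitner, Larcher, and
Lewko~\cite{ALL} brought additive energy into the subject. They showed that
$\eta(A_N)\ll N^{-\epsilon}$ is sufficient, and they asked whether energy of maximal
order is precisely the obstruction.

In an appendix to~\cite{ALL}, Bourgain showed that energy of maximal order is an
obstruction (see also Larcher and Stockinger~\cite{LS}), but that $\eta(A_N)\to0$ is
not sufficient. Walker~\cite{Wal} then showed that the primes, for which
$\eta(A_N)\ll1/\log N$, are not metric Poissonian. In the positive direction, Bloom,
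Chow, Gafni, and Walker~\cite{BCGW} reached logarithmic savings under a density
hypothesis. Bloom and Walker~\cite{BW} proved that $\eta(A_N)\ll(\log N)^{-C}$
suffices, for a large constant~$C$. Aistleitner, Lachmann, and Technau~\cite{ALT}
showed that no threshold for the energy characterizes the metric Poissonian property.

These results leave open what happens for convergence in measure when $\eta$ tends
to~$0$ slowly. Even for this weaker mode of convergence, we know of no earlier
criterion in terms of energy alone that dispenses with the power of $\log N$. Here is
the answer.

\begin{theorem}\label{main}
Let $A_1,A_2,\dots$ be finite sets of integers with $|A_j|\to\infty$. The conditions
below are equivalent:
\begin{enumerate}
\item[\textup{(a)}] $E(A_j)=o(|A_j|^3)$;
\item[\textup{(b)}] $R_{A_j}(s,\cdot)\to2s$ in $L^1[0,1]$ for every $s>0$;
\item[\textup{(c)}] $R_{A_j}(s,\cdot)\to2s$ in measure on $[0,1]$ for every $s>0$;
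\item[\textup{(d)}] every subsequence of $(A_j)$ has a further subsequence that is
Poissonian at almost every~$\alpha$.
\end{enumerate}
Moreover, if $A$ is any set of $N\ge2$ integers and $0<s<N/2$, then
\begin{equation}\label{upper}
\int_0^1|R_A(s,\alpha)-2s|\,d\alpha\ll(s+\sqrt s\,)\,\eta(A)^{1/1000}.
\end{equation}
\end{theorem}

The substance of the theorem is~\eqref{upper}. We have not tried to optimize the
exponent. A power of $\eta(A)$ is the correct kind of bound, because the integral is
at least $\eta(A)^2/16$ when $s=\eta(A)/8$; see~\eqref{lower}.

Our first application concerns the number variance
\[
V_A(L,\alpha)=\int_0^1\bigl(\#\{a\in A:\|\alpha a-x\|\le L/(2N)\}-L\bigr)^2\,dx,
\]
whose value for a Poisson process is~$L$. If $L<N/2$, expanding the square gives
$V_A(L,\alpha)-L=\int_0^L(R_A(s,\alpha)-2s)\,ds$. Thus \eqref{upper} implies the
following estimate, which allows $L$ to grow.

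\begin{corollary}
If $1\le L<N/2$, then
\[
\int_0^1\Bigl|\frac{V_A(L,\alpha)}{L}-1\Bigr|\,d\alpha\ll L\,\eta(A)^{1/1000}.
\]
\end{corollary}

The theorem also has almost everywhere consequences under a very small saving.

\begin{corollary}\label{logdensity}
Let $A_N$ consist of the first $N$ terms of an increasing sequence of integers. If
$\eta(A_N)\ll(\log\log N)^{-2000}$ for large $N$, then for almost every $\alpha$
\[
\lim_{X\to\infty}\frac1{\log X}\sum_{2\le N\le X}\frac{|R_{A_N}(s,\alpha)-2s|}{N}=0
\quad\text{for every } s>0.
\]
\end{corollary}

To see this, fix $s$. By \eqref{upper}, the expression following the limit sign has
integral $O((\log\log X)^{-2})$ over $[0,1]$. These bounds are summable along
$X_k=\exp(2^k)$, so the expression tends to $0$ almost everywhere along that sequence.
The sum over $N$ increases with $X$ and $\log X_{k+1}=2\log X_k$, so the full limit is
also~$0$. Because $R_A(s,\alpha)$ increases with $s$, it is enough to have this for
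rational~$s$.

Corollary~\ref{logdensity} applies to the primes. Hence the failure found by Walker
disappears when one averages logarithmically over~$N$.

We can also recover the theorem of Bloom and Walker. Suppose that
$\eta(A_N)\ll(\log N)^{-3000}$, and put $N_k=\lceil\exp\sqrt k\,\rceil$. The bounds
\eqref{upper} for the sets $A_{N_k}$ are summable, so these sets are Poissonian at
almost every~$\alpha$. If $N_k\le N\le N_{k+1}$ and $\gamma=N_{k+1}/N_k$, then
\[
\gamma^{-1}R_{A_{N_k}}(s/\gamma,\alpha)\le R_{A_N}(s,\alpha)
\le\gamma R_{A_{N_{k+1}}}(\gamma s,\alpha).
\]
Since $\gamma\to1$, the sequence is metric Poissonian.

We turn to the mode of convergence in Theorem~\ref{main}. The examples of Bourgain
and Walker show that the passage to a subsequence in (d) cannot be omitted. Nor can
$L^1$ be replaced by $L^2$ in~(b). Indeed, let
\[
A=\{1,2,4,\dots,2^{k-1}\}+2^{k+1}\{1,2,\dots,M\}.
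\]
Then $N=kM$ and $E(A)\le2k^2M^3$, so $\eta(A)\le2/k$. For positive integers $h,h'$,
the set of $\alpha\in[0,1]$ on which both $\|h\alpha\|$ and $\|h'\alpha\|$ are at most
$s/N$ has measure at least $(2s/N)\gcd(h,h')/\max(h,h')$; consider the $\alpha$ near
the multiples of $1/\gcd(h,h')$. Because $r(2^{k+1}i)\ge N/2$ for $1\le i\le M/2$,
we get
\[
\int_0^1R_A(s,\alpha)^2\,d\alpha
\ge\frac{s}{2N}\sum_{i,i'\le M/2}\frac{\gcd(i,i')}{\max(i,i')}
\gg\frac{s\log M}{k}.
\]
With $M=2^{k^2}$, the normalized energy tends to $0$ while the variance tends
to~$\infty$. Thus no improvement of the variance estimates through GCD sums in
\cite{ALL} and~\cite{BW} could prove Theorem~\ref{main}.

Instead we discard the part of $R_A$ that comes from many pairs being attracted to the
same rational approximation of~$\alpha$. What remains has small variance, and the
work lies in showing that the discarded part has small integral. Several ingredients
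come from elsewhere. Grouping approximations by their reduced form goes back to Duffin
and Schaeffer~\cite{DS}. The use of neighboring elements in Lemma~\ref{steps} is
modeled on an argument of Solymosi~\cite{Sol}. Lemma~\ref{sieve} is a version, with
composite moduli, of Gallagher's larger sieve~\cite{Gal}. Finally, writing a
difference as a sum along a path of length three, as we do in Section~4, is a device
from proofs of the Balog--Szemer\'edi--Gowers theorem; see~\cite{SSV}.

\section{Some Lemmas}

Our first lemma says that intervals with \emph{different} rational centers overlap no
more than independence would predict. For a nonzero integer $h$, a number
$x\in h^{-1}\Z$, and $\delta>0$, let $I(h,x)$ be the closed interval with center $x$
and radius $\delta/|h|$.

\begin{lemma}\label{overlap}
If $h$ and $h'$ are nonzero integers, then
\[
\sum_{\substack{x\in h^{-1}\Z,\ x'\in h'^{-1}\Z\\ x\ne x'}}
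\bigl|[0,1]\cap I(h,x)\cap I(h',x')\bigr|\le4\delta^2.
\]
\end{lemma}

\begin{proof}
We may assume that $h,h'>0$. Let $g=\gcd(h,h')$, and let $\psi$ be the convolution of
the indicator functions of $I(h,0)$ and $I(h',0)$. By periodicity, the sum equals
$\sum\psi(x'-x)$, taken over the same pairs but with $0\le x<1$. Under this
restriction $x'-x$ runs through the nonzero multiples of $g/(hh')$, taking each value
$g$ times. The function $\psi$ is even and is nonincreasing on $[0,\infty)$. Hence
the sum is
\[
g\sum_{n\ne0}\psi\Bigl(\frac{ng}{hh'}\Bigr)\le hh'\int_{-\infty}^\infty\psi
=4\delta^2. \qedhere
\]
\end{proof}

Now fix a set $A$ of $N\ge2$ integers. For $\omega=(q,y)$, where $q$ is a positive
integer and $y>0$, define a graph on $A$ by
\[
G(\omega)=\{(a,b)\in A^2: q\mid a-b,\ 0<|a-b|\le y\}.
\]
Thus $|G(\omega)|$ counts ordered pairs. Let $m(\omega)$ be the largest number of
points of $A$ covered by a matching (a family of disjoint edges) in this graph. With
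$\varphi$ denoting Euler's function, define a measure $\nu$ by
\[
\int F\,d\nu=\sum_{q=1}^\infty\varphi(q)\int_0^\infty F(q,y)\,\frac{dy}{y^2}.
\]
Because $\sum_{q\mid n}\varphi(q)=|n|$, we have
\begin{equation}\label{nu}
\nu\{(q,y): q\mid n,\ y\ge Y\}=|n|/Y
\end{equation}
for every nonzero integer $n$ and every $Y>0$. In particular,
$\int|G|\,d\nu=N(N-1)$.

The next lemma shows that, up to a small error, the size of $G(\omega)$ is controlled
by its matchings.

\begin{lemma}\label{steps}
For each positive integer $t$ there is a function $L_t\ge0$ such that
\[
|G(\omega)|\le2t\,m(\omega)+L_t(\omega)\quad\text{for all }\omega,
\qquad\text{and}\qquad\int L_t\,d\nu\le\frac{256N^2}{t}.
\]
\end{lemma}

\begin{proof}
Suppose $(a,b)\in G(\omega)$ and $a<b$. List the elements of $A\cap[a,b]$ that are
congruent to $a$ modulo $q$ as $a=c_0<c_1<\dots<c_k=b$. Call $k$ the \emph{step} of
the edge $\{a,b\}$, and call an edge of step $1$ a \emph{link}. Thus an edge of step
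$k$ spans $k$ links $\{c_{i-1},c_i\}$.

The links form disjoint paths. Taking alternate links on each path, starting with the
first, shows that there are at most $m(\omega)$ links. An edge is determined by its
first link and its step, so there are at most $t\,m(\omega)$ edges of step less
than~$t$. The first assertion follows if we let $L_t(\omega)$ be twice the number of
edges of step at least~$t$.

Let $T$ be a positive integer. Call a link \emph{short} if its endpoints differ by at
most $4y/T$ and their positions in the increasing enumeration of $A$ differ by at most
$4N/T$. At most $4N^2/T$ two-element subsets of $A$ satisfy the second condition.
By~\eqref{nu}, each of them is a short link on a set of $\omega$ of measure at most
$4/T$. So the number $S(\omega)$ of short links satisfies
$\int S\,d\nu\le16N^2/T^2$.

Consider an edge with step in $[T,2T)$. The lengths of its links add up to at most
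$y$, and the differences of their positions add up to at most~$N$. Hence each of the
two conditions fails for at most $T/4$ of its links, and at least $T/2$ of them are
short. A given link is spanned by at most $k$ edges of step $k$, and so by at most
$2T^2$ edges with step in $[T,2T)$. The number of edges with step in $[T,2T)$ is
therefore at most $4T\,S(\omega)$, and its integral is at most $64N^2/T$. Now sum
over $T=t,2t,4t,\dots$.
\end{proof}

The last lemma does not involve $A$. For $\rho\in\Q$, let $\num(\rho)$ be the absolute
value of the numerator of $\rho$ in lowest terms, with $\num(0)=0$. Given a real
number $Q\ge1$, put
\begin{equation}\label{fdef}
f(\rho)=\sum_{\substack{1\le u\le2Q\\ u\mid\num(\rho)}}\frac1{\sqrt u},
\qquad
D=1+\log(2Q)+\max_{1\le n\le8Q^2}\tau(n),
\end{equation}
where $\tau(n)$ is the number of positive divisors of~$n$. By the classical divisor
bound, $D=O_\epsilon(Q^\epsilon)$ for every $\epsilon>0$.

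\begin{lemma}\label{sieve}
We have $f(\rho\rho')\le f(\rho)f(\rho')$ for all $\rho,\rho'\in\Q$. Furthermore,
suppose that $p$ is a nonnegative function on the rationals in $[-1,1]$ with
denominator at most $2Q$, that $\sum_\lambda p(\lambda)\le W$, and that
$p(\lambda)\le W/Q$ for each~$\lambda$. Then
\[
\sum_\lambda p(\lambda)f(\lambda-\rho)\le2DW\quad\text{for every }\rho\in\Q.
\]
\end{lemma}

\begin{proof}
Every positive divisor of $\num(\rho\rho')$ is the product of a positive divisor of
$\num(\rho)$ and a positive divisor of $\num(\rho')$. This gives the first assertion.

For the second, let $W_u$ be the sum of $p(\lambda)$ over those $\lambda$ for which
$u\mid\num(\lambda-\rho)$. The rationals whose numerator is divisible by $u$ form an
additive group. So if $\lambda$ and $\lambda'$ both contribute to $W_u$, then
$u\mid\num(\lambda-\lambda')$. If $\lambda\ne\lambda'$, this numerator lies between
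$1$ and $8Q^2$ and has at most $D$ divisors. Thus
\[
\sum_{u\le2Q}W_u^2\le DW^2+2Q\sum_\lambda p(\lambda)^2\le(D+2)W^2\le3DW^2.
\]
The sum to be estimated equals $\sum_{u\le2Q}W_u/\sqrt u$. Since
$\sum_{u\le2Q}1/u\le D$, the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{The Proof}

We keep the notation of Section~3 and write $\eta=\eta(A)$. The heart of the proof is
the following proposition, which says that a set of small energy rarely has a large
matching.

\begin{proposition}\label{matchings}
If $0<\kappa\le1$, then
\[
\nu\{\omega: m(\omega)\ge\kappa N\}\ll\kappa^{-2}\eta^{1/81}N.
\]
\end{proposition}

\begin{proof}
Let $\Omega$ be the set in question; we may assume that $\nu(\Omega)>0$. Because
$m\le|G|$, we have $\kappa N\nu(\Omega)\le N^2$. Hence
\[
K=\frac{N}{\kappa^2\nu(\Omega)}
\]
satisfies $K\ge1$. We must show that $K\eta^{1/81}\gg1$.

For each $\omega\in\Omega$, fix a largest matching in $G(\omega)$, with the choice
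depending only on the graph. Let $M(\omega)$ consist of its edges, each taken in both
orientations. Then $|M(\omega)|\ge\kappa N$, and each point of $A$ occurs at most once
as a first coordinate in $M(\omega)$ and at most once as a second coordinate.

Choose $\omega=(q,y)\in\Omega$ at random with law $\nu/\nu(\Omega)$. Then choose two
pairs $(a_0,b_0)$ and $(a,b)$ independently and uniformly from $M(\omega)$. Put
$h=a_0-b_0$, and let $d$ be the denominator of $(a-b)/h$ in lowest terms. Since $q$
divides both $h$ and $a-b$, we always have
\begin{equation}\label{divides}
dq\mid h.
\end{equation}

For all $i,j,k\in A$ and every positive integer $u$,
\begin{equation}\label{basic}
\Prob\bigl(a_0=i,\ b_0=j,\ a=k,\ uq\mid h\bigr)\le\frac{K}{uN^3}.
\end{equation}
Indeed, given $\omega$, the event has probability at most $(\kappa N)^{-2}$. It is
impossible unless $i\ne j$, $uq\mid i-j$, and $y\ge|i-j|$, and by \eqref{nu} these
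$\omega$ have $\nu$-measure at most $1/u$. The same bound holds with $b=k$ in place of
$a=k$. Two consequences will be needed. First, taking $u=1$ and summing over $k$ shows
that $(a_0,b_0)$, and hence also $(a,b)$, takes each value with probability at most
$K/N^2$. Second, the quadruple $(a_0,b_0,a,b)$ determines $d$. So by \eqref{divides}
and \eqref{basic}, it takes each value with probability at most $K/(dN^3)$.

The two pairs are exchangeable, so $|a-b|\le|h|$ with probability at least~$1/2$. We
will split this event according to the size of~$d$.

Small values of $d$ are controlled by the energy. For each nonzero rational $\lambda$,
the number of possible quadruples with $a-b=\lambda h$ is at most
$\sum_{n\ne0}r(n)r(\lambda n)$, which is at most $\eta N^3$ by the Cauchy--Schwarz
inequality. At most $2d$ nonzero rationals in $[-1,1]$ have denominator~$d$. Hence
\begin{equation}\label{small}
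\Prob\bigl(|a-b|\le|h|,\ d<Q_0\bigr)\le2K\eta Q_0\quad\text{for all }Q_0\ge1.
\end{equation}

To handle large values of $d$, fix $Q\ge1$. Let $H$ be the event that $|a-b|\le|h|$
and $Q\le d<2Q$, and let $\sigma=\Prob(H)$. We claim that
\begin{equation}\label{large}
\sigma\ll KQ^{-1/80}.
\end{equation}
Assume that $\sigma>0$, let $f$ and $D$ be as in \eqref{fdef}, and define
\[
\pi(k,l)=\Prob(H,\ a=k,\ b=l)\qquad(k,l\in A).
\]
The matrix $\pi$ is symmetric and vanishes on the diagonal. Its entries are at most
$K/N^2$, and their sum is~$\sigma$.

We first show that
\begin{equation}\label{fewdivisors}
\sum_{k\ne l}\pi(k,l)\,f\Bigl(\frac{k-z}{k-l}\Bigr)\le2D^2K
\quad\text{for every }z\in\Z.
\end{equation}
Fix $i,j,l\in A$ with $i\ne j$, and set
\[
p(\lambda)=\Prob\bigl(H,\ a_0=i,\ b_0=j,\ b=l,\ (a-b)/h=\lambda\bigr).
\]
By \eqref{basic} and its second consequence, $p$ satisfies the hypotheses of
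Lemma~\ref{sieve} with $W=K/N^3$. Apply that lemma with $\rho=(z-l)/(i-j)$, so that
$\lambda-\rho=(a-z)/h$, and sum over $i,j,l$. We find that the expectation of
$\one_H\,f((a-z)/h)$ is at most $2DK$. On $H$ we have $\num(h/(a-b))=d<2Q$, and so
\begin{equation}\label{ratio}
f\Bigl(\frac{h}{a-b}\Bigr)\le D.
\end{equation}
Now \eqref{fewdivisors} follows from the submultiplicativity of~$f$.

Next we complete the edge $(a,b)$ to a cycle of length four. By a \emph{configuration}
we mean an outcome in $H$ together with two points $v,w\in A$. We weight the
configurations by the product of $\Prob$ with counting measure on $A^2$, multiplied by
the factor
\begin{equation}\label{factor}
\pi(a,v)\,\pi(v,w)\,\pi(w,b)\le K^3/N^6.
\end{equation}
Configurations for which this factor vanishes will be ignored; thus $a-v$, $v-w$, and
$w-b$ are nonzero. The total weight is the trace of $\pi^4$. Testing $\pi$ on a
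constant vector shows that it has an eigenvalue that is at least $\sigma/N$. So the
total weight is at least $\sigma^4/N^4$.

Let $T=12D^2K^4/\sigma^4$, so that $T\ge1$. Call a configuration \emph{regular} if
\begin{equation}\label{regular}
f\Bigl(\frac{a-b}{a-v}\Bigr)\le T,\qquad
f\Bigl(\frac{v-a}{v-w}\Bigr)\le T,\qquad
f\Bigl(\frac{b-a}{b-w}\Bigr)\le T.
\end{equation}
The configurations with given values of $a,b,v,w$ have total weight
$\pi(a,b)\pi(a,v)\pi(v,w)\pi(w,b)$. To estimate the weight of those that violate the
first inequality, fix $b$ and $w$, bound each factor other than $\pi(a,v)$ by $K/N^2$,
and use \eqref{fewdivisors} with $z=b$. The result is at most
\[
N^2\cdot\frac{K^3}{N^6}\cdot\frac{2D^2K}{T}=\frac{\sigma^4}{6N^4}.
\]
The same bound holds for the second inequality (fix $a,b$, keep $\pi(v,w)$, and take
$z=a$) and for the third (fix $a,v$, keep $\pi(b,w)$, and take $z=a$). Hence the
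regular configurations have weight at least $\sigma^4/(2N^4)$.

We now bound this weight from above. For a regular configuration, put
\[
\rho_1=\frac h{a-v},\qquad\rho_2=\frac h{v-w},\qquad\rho_3=\frac h{w-b}.
\]
By \eqref{ratio}, \eqref{regular}, and submultiplicativity,
\begin{equation}\label{rhos}
f(\rho_n)\le DT^2\qquad(n=1,2,3).
\end{equation}
Because $(a-b)/h=1/\rho_1+1/\rho_2+1/\rho_3$, the denominator $d$ divides the product
of the three numbers $\num(\rho_n)$. So $d=u_1u_2u_3$ with $u_n\mid\num(\rho_n)$.
Taking the largest of these factors and using \eqref{divides}, we obtain an index $n$
and an integer $u$ such that
\begin{equation}\label{u}
u\mid\num(\rho_n),\qquad Q^{1/3}\le u\le2Q,\qquad uq\mid h.
\end{equation}

The point is that none of the $\rho_n$ involves both $a$ and $b$. Suppose $n$ is $1$
or~$2$, and fix the values of $a_0,b_0,a,v,w$; there are at most $N^5$ choices. These
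values determine $\rho_n$, and we need only consider choices for which \eqref{rhos}
holds for this~$n$. By \eqref{basic}, the probability that $a_0,b_0,a$ take the fixed
values and that \eqref{u} holds for some $u$ is at most
\[
\frac K{N^3}\sum_{\substack{u\mid\num(\rho_n)\\ Q^{1/3}\le u\le2Q}}\frac1u
\le\frac K{N^3}\,Q^{-1/6}f(\rho_n)\le\frac{KDT^2}{N^3Q^{1/6}}.
\]
For $n=3$ we fix $a_0,b_0,b,v,w$ instead and get the same bound. Multiplying by the
number of choices and by the bound in \eqref{factor}, we conclude that
\[
\frac{\sigma^4}{2N^4}\le\frac{3K^4DT^2}{N^4Q^{1/6}}.
\]
Substituting the value of $T$ gives $\sigma^{12}\le864\,K^{12}D^5Q^{-1/6}$. The
divisor bound now yields~\eqref{large}.

Finally, add \eqref{small} to the estimates \eqref{large} for $Q=Q_0,2Q_0,4Q_0,\dots$.
This gives
\[
1\ll K\eta Q_0+KQ_0^{-1/80}.
\]
With $Q_0=\eta^{-80/81}$ we obtain $K\eta^{1/81}\gg1$, as required.
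\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first prove \eqref{upper}, and then the implications
\[
\text{(a) $\Rightarrow$ (b) $\Rightarrow$ (c) $\Rightarrow$ (d) $\Rightarrow$ (a).}
\]

Let $t=\lceil\eta^{-1/486}\rceil$, and suppose that $|G(\omega)|>N/t$. By
Lemma~\ref{steps}, either $|G(\omega)|\le2L_t(\omega)$ or
$|G(\omega)|\le4t\,m(\omega)$. In the second case $m(\omega)\ge N/(4t^2)$ and
$|G(\omega)|\le4tN$. So Lemma~\ref{steps} and Proposition~\ref{matchings} give
\begin{equation}\label{heavy}
\int_{\{|G|>N/t\}}|G|\,d\nu\ll\frac{N^2}{t}+t^5\eta^{1/81}N^2\ll\eta^{1/486}N^2.
\end{equation}

Fix $s$ with $0<s<N/2$. Put $\delta=s/N$ and $R(\alpha)=R_A(s,\alpha)$. The integral
of $R$ over $[0,1]$ is $\mu=2\delta(N-1)$. For $x\in\Q$, let
\[
n_x(\alpha)=\#\bigl\{(a,b)\in A^2: a\ne b,\ (a-b)x\in\Z,\ |a-b|\,|\alpha-x|\le\delta\bigr\}.
\]
Because $\delta<1/2$, each pair counted by $R(\alpha)$ is counted by exactly one
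$n_x(\alpha)$. Thus $R=N^{-1}\sum_x n_x$. Write $R=R_1+R_2$, where $R_1$ collects the
terms with $n_x\le N/t$ and $R_2$ collects the others.

If $x$ has denominator $q$ and $\alpha\ne x$, then
$n_x(\alpha)=|G(q,\delta/|\alpha-x|)|$. There are $\varphi(q)$ such $x$ in $[0,1)$.
Periodicity, the substitution $y=\delta/|\alpha-x|$, and \eqref{heavy} therefore give
\begin{equation}\label{theta}
\theta:=\int_0^1R_2\,d\alpha=\frac{2\delta}{N}\int_{\{|G|>N/t\}}|G|\,d\nu
\ll s\,\eta^{1/486}.
\end{equation}

As for $R_1$, we have
\[
R_1^2\le\frac{R_1}{t}+\frac1{N^2}\sum_{x\ne x'}n_xn_{x'}.
\]
Apply Lemma~\ref{overlap} to the differences of each of the $N^2(N-1)^2$ choices of
two ordered pairs. This shows that the last term has integral at most
$4\delta^2(N-1)^2=\mu^2$. Since $R_1$ has integral $\mu-\theta$, its variance is at
most
\[
\frac\mu t+\mu^2-(\mu-\theta)^2\le\mu\Bigl(\frac1t+2\theta\Bigr).
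\]
Also $|\mu-2s|=2s/N\le4s\eta$. Hence
\[
\int_0^1|R-2s|\,d\alpha\le\sqrt{\mu\Bigl(\frac1t+2\theta\Bigr)}+2\theta+4s\eta
\ll(s+\sqrt s\,)\,\eta^{1/972},
\]
where we have used \eqref{theta} and $\mu\le2s$. This proves~\eqref{upper}.

Condition (a) says that $\eta(A_j)\to0$, so \eqref{upper} shows that (a) implies~(b).
Markov's inequality shows that (b) implies~(c).

Assume (c), and take any subsequence. A diagonal argument gives a further subsequence
along which $R_{A_j}(s,\alpha)\to2s$ for almost every $\alpha$ and all rational $s>0$.
Monotonicity in $s$ extends this to all $s>0$. Thus (c) implies~(d).

To show that (d) implies (a), we first establish the lower bound
\begin{equation}\label{lower}
\int_0^1|R_A(s,\alpha)-2s|\,d\alpha\ge\frac{s\eta}{2}\qquad\text{for }0<s\le\eta/8.
\end{equation}
Let $P$ be the set of $h\ne0$ with $r(h)\ge\eta N/2$. The other nonzero $h$ contribute
at most $\eta N^3/2$ to $\sum r(h)^2$. Since $r\le N$, it follows that
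$\sum_{h\in P}r(h)\ge\eta N^2/2$. So the part $R_P$ of $R_A(s,\cdot)$ that comes from
differences in $P$ has integral at least $s\eta$. Wherever $R_P>0$, we have
$R_A\ge\eta/2\ge4s$ and hence $R_A-2s\ge R_A/2\ge R_P/2$. This gives~\eqref{lower}.

Now assume that (d) holds and (a) fails. After passing to a subsequence, we may suppose
that $\eta(A_j)\ge\eta_0>0$ for all $j$ and that the sets are Poissonian at almost
every~$\alpha$. Let $s=\eta_0/8$. The nonnegative functions $R_{A_j}(s,\cdot)$ tend
to $2s$ almost everywhere, and their integrals tend to~$2s$. By Scheff\'e's lemma they
tend to $2s$ in $L^1[0,1]$. This contradicts \eqref{lower}, so (d) implies~(a).
\end{proof}

\end{document}
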